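\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Eigenvalues of nonhomogeneous random matrices]{Dimension-free eigenvalue estimates for\\ nonhomogeneous random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a square matrix whose entries $X_{ij}=b_{ij}g_{ij}$ are independent centered Gaussian variables with arbitrary variances. We prove that its spectral radius satisfies
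$$
\E\rho(X)\asymp\E\sqrt{\rho\big((g_i^2b_{ij}^2)\big)}
$$
with universal constants, and we compute both sides in terms of the coefficients $b_{ij}$. We also determine the expected number of eigenvalues outside every disc centered at the origin, up to universal factors in the number and in the radius. The underlying upper bound holds for every random matrix with independent rows. A two-sided version holds, without moment assumptions, for all independent entries that are rotation invariant, or real, symmetric and unimodal. The proofs rest on a comparison principle for random resultants.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $X$ be an $n\times n$ matrix with independent entries $X_{ij}=b_{ij}g_{ij}$, where $b_{ij}\ge0$ and the $g_{ij}$ are standard Gaussian. The large singular values of $X$ are understood for every choice of coefficients. Building on \cite{BvH,vH}, Lata{\l}a, van Handel and Youssef \cite{LvHY} showed that the operator norm of $X$, and each Schatten $p$-norm with $p\ge2$, is determined up to a universal constant by the Euclidean norms of the rows and columns.

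As $X$ is not normal, this leaves open the size of its \emph{eigenvalues}. These govern the growth of the powers of $X$, and with it the stability of linear dynamics on a network with random couplings. The norm can be a very poor guide to them: a strictly triangular matrix has spectral radius $\rho(X)=0$, however large its entries are.

Precise results on $\rho(X)$ have required assumptions on the variance profile
$$
S:=(b_{ij}^2).
$$
The i.i.d.\ case is treated in \cite{Gem,BCG}. When all variances are of the same order, Alt, Erd\H{o}s and Kr\"uger \cite{AEK} proved that $\rho(X)$ is asymptotic to $\sqrt{\rho(S)}$. Upper bounds for sparser profiles, effective when individual variances are small compared with the row sums, appear in \cite{BBK,HL,Han}. For the bulk of the spectrum, Han and Song \cite{HS} recently proved the circular law for all doubly stochastic profiles with small entries, and studied more general profiles. Limit laws of this kind do not see a vanishing fraction of the eigenvalues. To our knowledge, no two-sided estimate of $\rho(X)$ was known that is valid for all profiles. Our first result is such an estimate.

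A \emph{cycle} $\gamma$ of length $|\gamma|=\ell\ge1$ is a sequence of distinct indices $(j_1,\ldots,j_\ell)$, taken up to rotation. Its weight in a matrix $Q$ is $Q_\gamma:=Q_{j_1j_2}\cdots Q_{j_\ell j_1}$. Set
$$
c_{i,\ell}(x):=\sum_{\gamma\ni i,\,|\gamma|=\ell}S_\gamma\prod_{j\in\gamma}x_j,
\qquad
\kappa_i(p):=\max_{\ell\le n}\ \max_{t\ge0,\,\sum_jt_j\le p}c_{i,\ell}(1+t)^{1/2\ell}.
$$

\begin{thm}\label{thm:radius}
Let $X_{ij}=b_{ij}g_{ij}$, where $g_{ij}$, $i,j\le n$, are i.i.d.\ standard real or complex Gaussian variables. Let $g_1,\ldots,g_n$ be i.i.d.\ standard real Gaussian variables. Then
$$
\E\rho(X)\asymp\E\sqrt{\rho\big((g_i^2b_{ij}^2)\big)}\asymp\max_{k\le n}\kappa_k^*(\log k),
$$
where $\kappa_k^*(p)$ is the $k$th largest of $\kappa_1(p),\ldots,\kappa_n(p)$. The constants are universal.
\end{thm}

The formula simplifies when the profile is symmetric. The entries $X_{ij}$ and $X_{ji}$ are still independent here.

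\begin{cor}\label{cor:sym}
If in addition $b_{ij}=b_{ji}$ for all $i,j$, then
$$
\E\rho(X)\asymp\|S\|^{1/2}+\max_i\alpha_i^*(\log i)^{1/4}+\max_i\beta_i^*\sqrt{\log i},
$$
where $\alpha_i:=(\sum_jb_{ij}^4)^{1/4}$, $\beta_i:=\max_jb_{ij}$, and a star denotes nonincreasing rearrangement.
\end{cor}

\subsection{Probabilistic formulation and the rest of the spectrum}

By the Collatz--Wielandt formula, a nonnegative matrix $Q$ has $\rho(Q)=\inf_{w>0}\max_i(Qw)_i/w_i$. Thus Theorem \ref{thm:radius} says that
$$
\E\rho(X)\asymp\E\Bigg[\inf_{w>0}\max_i\frac{|g_i|}{w_i}\sqrt{\sum_jb_{ij}^2w_j^2}\Bigg].
$$
Euclidean norms of rows again decide the answer. They must now be minimized over diagonal similarities, and each row fluctuates as if it carried a single Gaussian variable. In particular, the rows of $X$ itself would give the wrong result.

\begin{example}
Let $(b_{ij})$ be the adjacency matrix of $\lceil e^{\sqrt d}\rceil$ disjoint stars with $d$ leaves each. Corollary \ref{cor:sym} gives $\E\rho(X)\asymp d^{3/8}$. The operator norm is of order $d^{1/2}$, while $\sqrt{\rho(S)}$ and $\sqrt{\rho((|X_{ij}|^2))}$ are of order $d^{1/4}$.
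\end{example}

The same principle describes all the eigenvalues $\lambda_1,\ldots,\lambda_n$, and is not confined to Gaussian matrices. For any random matrix $X$ with rows $x_i$, write $x_i\cdot u=\sum_jX_{ij}u_j$ and define the weak moments
$$
\|w\|_{i,m}:=\sup_{u:\,|u_j|\le|w_j|\,\forall j}\big(\E|x_i\cdot u|^m\big)^{1/m}.
$$
Let $N_1,\ldots,N_n$ be i.i.d.\ with $\P[N_i=m]=2^{-m}$ for $m\ge1$, and put
$$
\Lambda(r):=\inf_{w>0}\sum_i\log_+\frac{\|w\|_{i,N_i}}{rw_i}.
$$
For Gaussian entries $\|w\|_{i,m}\asymp\sqrt m\,(\sum_jb_{ij}^2w_j^2)^{1/2}$, so $\sqrt{N_i}$ takes the place of $|g_i|$.

\begin{thm}\label{thm:main}
Let $X$ be any $n\times n$ random matrix with independent rows. Then
$$
\E\sum_i\log_+\frac{|\lambda_i|}{r}\le\E\Lambda(r/160)\qquad\text{for all }r>0.
$$
Suppose that $X_{ij}=b_{ij}\xi_{ij}$ or $X_{ij}=b_{ij}\re\xi_{ij}$, where the $\xi_{ij}$ are i.i.d., and either standard complex Gaussian or uniform on the unit circle. Then also
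$$
\E\sum_i\log_+\frac{|\lambda_i|}{r}\ge\E\Lambda(Cr)\qquad\text{for all }r>0,
$$
where $C$ is a universal constant.
\end{thm}

Neither inequality has an error term. They therefore apply at every radius, from the bulk to the region where even one eigenvalue is unlikely.

\begin{cor}\label{cor:count}
Let $X$ be as in the second part of Theorem \ref{thm:main}, and let $\Delta(r):=\E\Lambda(r)-\E\Lambda(er)$. Then, with a universal constant $C$,
$$
\tfrac12\Delta(Cr)\le\E\,\#\{i:|\lambda_i|>r\}\le2\Delta(r/C)\qquad\text{for all }r>0.
$$
\end{cor}

\subsection{Main ideas of the proof}

The usual route to non-Hermitian spectra passes through the least singular value of $X-z$, which can be exponentially small for general profiles \cite{Tik}. We do not use singular values. We regard $\det(1-X)$ as the resultant of the linear forms $u_i-x_i\cdot u$. By Poisson's formula, the expected logarithm of the resultant of independent random forms $f_i$ depends monotonically on the functions $u\mapsto\E\log|f_i(u)|$. We may therefore replace each row by a form of very high degree, whose size at every point is controlled by the one variable $N_i$. After this replacement we can condition on all the $N_i$, and only then choose the similarity $w$.

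The same device reduces the lower bound to a deterministic inequality for families of disjoint cycles, which we prove using Schrijver's bound on permanents. For Theorem \ref{thm:radius} we must also exclude that the mean number of large eigenvalues comes from a rare event. We do so by finding many disjoint blocks of $X$, each of which has a small independent chance of producing a large eigenvalue.

Several ingredients have precedents. Averaging the zeros of independent polynomials one equation at a time is classical \cite{EK}, and the dependence of resultants on such potentials is familiar from the theory of heights (see, e.g., \cite{PS}). Our row expansion adapts the analysis of Barvinok's permanent estimator \cite{Bar}. For deterministic $X$, the upper bound of Theorem \ref{thm:main} is, up to the constant, Schneider's bound on products of eigenvalues by products of row sums \cite{Schn}.

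\subsection{Non-Gaussian entries}

By conditioning, Theorem \ref{thm:main} gives two-sided estimates for all independent entries that are rotation invariant, or real, symmetric and unimodal (Corollary \ref{cor:general}). Some restriction is needed, as the lower bound fails for random signs. We note that these estimates, like Corollary \ref{cor:count}, concern the mean eigenvalue distribution. The two-sided formula for $\E\rho(X)$ is proved for Gaussian entries only.

\subsection{Overview and notation}

Section \ref{sec:eig} proves Theorem \ref{thm:main} and Corollary \ref{cor:count}. Section \ref{sec:radius} proves Theorem \ref{thm:radius} and Corollary \ref{cor:sym}. Section \ref{sec:ext} treats general entries and gives a bound with a sharp constant.

Throughout, $c,C$ and the constants implicit in $\lesssim$ and $\asymp$ are universal. Integrals $\int dy$ are taken over the unit circle $\T$ with its uniform probability measure. By Jensen's formula,
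$$
M(X):=\sum_i\log_+|\lambda_i|=\int\log|\det(1-yX)|\,dy.
$$
We write $Q_J$ for the principal submatrix of $Q$ on $J\subseteq[n]$. For $Q\ge0$ we set
$$
\Phi(Q):=\inf_{w>0}\sum_i\log_+\frac{(Qw)_i}{w_i}\ \ge\ \log_+\rho(Q).
$$
A seminorm on $\C^n$ is \emph{monotone} if $\|u\|\le\|v\|$ whenever $|u_j|\le|v_j|$ for all $j$. A vector $a\ge0$ is a \emph{minorant} of it if $a\cdot w\le\|w\|$ for all $w\ge0$. By the Hahn--Banach theorem, equality is attained at each $w\ge0$ by some minorant. Hence
\begin{equation}\label{eq:gibbs}
\log\|w\|=\max_{a,q}\sum_jq_j\log\frac{a_jw_j}{q_j},
\end{equation}
where $a$ ranges over minorants and $q$ over probability vectors. Terms with a vanishing coefficient are omitted from such sums.

\section{Eigenvalue estimates}\label{sec:eig}

In this section we prove Theorem \ref{thm:main}. By scaling, we may take $r=1$.

\subsection{A comparison principle}

We recall the standard properties of the resultant of $n$ forms (homogeneous polynomials) $f_1,\ldots,f_n$ of degree $d$ on $\C^n$; see \cite[Chapter 13]{GKZ}. It is a polynomial in their coefficients, homogeneous of degree $d^{n-1}$ in those of each $f_i$. It vanishes exactly when the forms have a common nonzero root. For a matrix $A$ with rows $a_i$,
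\begin{equation}\label{eq:resdet}
\Res\big((a_i\cdot u)^d\big)_i=(\det A)^{d^n},\qquad
\Res\Big(\sum_jA_{ij}u_j^d\Big)_i=(\det A)^{d^{n-1}}.
\end{equation}
Finally, given the forms $f_j$, $j\ne i$, there are $v_1,\ldots,v_{d^{n-1}}\in\C^n$ such that
\begin{equation}\label{eq:poisson}
\Res(f_1,\ldots,f_n)=\prod_kf_i(v_k)\quad\text{for all }f_i.
\end{equation}
For generic $f_j$ this is Poisson's formula, and the $v_k$ represent their common roots. The general case follows by continuity. Indeed, write the product as a scalar times a product over unit vectors, and pass to a subsequence along which these vectors converge. The scalars then converge too, and their limit can be absorbed into $v_1$.

Write $\cR(f_1,\ldots,f_n):=d^{-n}\log|\Res(f_1,\ldots,f_n)|$. All random forms below have coefficients with integrable $\log_+$. The \emph{potential} of a random form $f$ of degree $d$ is
$$
\phi_f(u):=\tfrac1d\,\E\log|f(u)|\in[-\infty,\infty).
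$$

\begin{lem}\label{lem:compare}
Let $(f_i)$ and $(f_i')$ be two systems of independent random forms of degree $d$. If $\phi_{f_i}\le\phi_{f_i'}+\delta_i$ on $\C^n$ for every $i$, then
$$
\E\cR(f_1,\ldots,f_n)\le\E\cR(f_1',\ldots,f_n')+\sum_i\delta_i.
$$
\end{lem}

\begin{proof}
Take the two systems independent, and replace one form at a time. When the other forms are fixed, \eqref{eq:poisson} shows that the expectation of $\cR$ over $f_i$ is the average of $\phi_{f_i}$ over the points $v_k$.
\end{proof}

Every monotone seminorm is nearly realized by a random form. Put $\varepsilon_d:=2n\log(d+1)/d$. We will let $d\to\infty$ with $n$ fixed.

\begin{lem}\label{lem:form}
For every monotone seminorm there is a random form $K$ of degree $d$ such that, for all $u\in\C^n$ and $z\in\C$,
$$
|K(u)|\le\|u\|^d,\qquad
\tfrac1d\E\log|z+K(u)|\ge\max\big(\tfrac1d\log|z|,\ \log\|u\|-\varepsilon_d\big).
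$$
\end{lem}

\begin{proof}
There are $B\le(d+1)^n$ monomials $u^\alpha$ of degree $d$. Let $c_\alpha$ be the largest constant with $c_\alpha|u^\alpha|\le\|u\|^d$ for all $u$. Set $K(u):=B^{-1}\sum_\alpha\omega_\alpha c_\alpha u^\alpha$, where the $\omega_\alpha$ are i.i.d.\ uniform on $\T$. The first claim is clear. Jensen's formula in the variables $\omega_\alpha$ shows that $\E\log|z+K(u)|$ is at least $\log|z|$, and at least $\log(c_\alpha|u^\alpha|/B)$ for each $\alpha$. Choose a minorant $a$ with $\sum_ja_j|u_j|=\|u\|$. The multinomial theorem gives $c_\alpha\ge\binom d\alpha a^\alpha$, so $\max_\alpha c_\alpha|u^\alpha|\ge\|u\|^d/B$.
\end{proof}

\subsection{The upper bound}

Replacing $x_i$ by $x_i1_{|x_i|\le L}$ decreases the weak moments. As $M$ is continuous and nonnegative, Fatou's lemma allows us to assume that $X$ is bounded. The next lemma constructs the form that replaces row $i$.

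\begin{lem}\label{lem:row}
There is a random polynomial $f_i(y,u)$, defined jointly with $N_i$, which is a form of degree $d$ in $u$, has degree at most $d$ in $y$, and satisfies:
\begin{enumerate}
\item $f_i(0,u)=u_i^d$;
\item $f_i(y,u)\ne0$ whenever $80|y|\,\|u\|_{i,N_i}<|u_i|$;
\item $\E\log|u_i-y\,x_i\cdot u|\le\frac1d\E\log|f_i(y,u)|+\varepsilon_d$ for all $u$ and all $y\in\T$.
\end{enumerate}
\end{lem}

\begin{proof}
Given $N_i=m$, let $K$ be the form of Lemma \ref{lem:form} for $\|\cdot\|_{i,m}$. Let $\omega\in\T$ be independent of $K$, with density $1+\re\omega$. Put $L:=\lfloor d/m\rfloor$ and $p_m(u):=\E(x_i\cdot u)^m$, and define
$$
f_i:=T+(40y)^dK(u),\qquad T:=u_i^{d-mL}\big(u_i^m-2\omega(2y)^mp_m(u)\big)^L.
$$
Property (1) is clear. In the region described in (2), the bound $|p_m(u)|\le\|u\|_{i,m}^m$ gives $|T|\ge(|u_i|/2)^d>|(40y)^dK(u)|$.

For (3), fix $y\in\T$ and $u$. Write $Y:=y\,x_i\cdot u$ and $s_m:=\|u\|_{i,m}$, which is nondecreasing in $m$. Set
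$$
\psi_m:=\tfrac1d\E[\log|f_i(y,u)|\mid N_i=m]+\varepsilon_d.
$$
We must show that $\E\log|u_i-Y|\le\sum_m2^{-m}\psi_m$. Lemma \ref{lem:form} gives $\psi_m\ge\log(40s_m)$, which settles the case $u_i=0$. By homogeneity we may now assume $u_i=1$. If $s_1>1/8$, then $\E\log|1-Y|\le\log(1+s_1)\le\log(40s_1)$, and we are done again.

The choice of density gives $\E\log|1-2\omega\zeta|=-\re\zeta$ for $|\zeta|<1/2$. When $s_m\le1/8$ we can apply this with $\zeta=2^m\E Y^m$, since $|\zeta|\le1/4$. As $|L/d-1/m|\le1/d$, Lemma \ref{lem:form} yields
\begin{equation}\label{eq:psi}
2^{-m}\psi_m\ge-\tfrac1m\re\E Y^m\qquad\text{if }s_m\le1/8.
\end{equation}
For all $z\in\C$ and $q\ge1$ we have
$$
\log|1-z|\le-\re\sum_{1\le m<q}\frac{z^m}m+2|2z|^q.
$$
(Use the power series if $|z|\le1/2$, and bound each term by its modulus otherwise.) If $s_q\le1/8$, this and \eqref{eq:psi} give
$$
\E\log|1-Y|\le-\re\sum_{m\le q}\frac{\E Y^m}m+3\cdot4^{-q}\le\sum_{m\le q}2^{-m}\psi_m+3\cdot4^{-q}.
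$$
If $s_q\le1/8$ for all $q$, let $q\to\infty$. Otherwise take the largest such $q$, and note that $\sum_{m>q}2^{-m}\psi_m\ge2^{-q}\log5\ge3\cdot4^{-q}$.
\end{proof}

\begin{lem}\label{lem:mahler}
Let $F(y_1,\ldots,y_n)$ be a polynomial of degree at most $D$ in each variable, with $F(0)=1$. Suppose that $F\ne0$ whenever $R_i|y_i|<1$ for all $i$, where $R_i\ge0$. Then
$$
\int\log|F(y,\ldots,y)|\,dy\le D\sum_i\log_+(2R_i).
$$
\end{lem}

\begin{proof}
Let $I:=\{i:R_i\ge1\}$. Obtain $G_y(t)$, $t\in\C^I$, from $F$ by setting $y_i=t_i/R_i$ for $i\in I$ and $y_i=y$ for $i\notin I$. If $|y|\le1$ and $t\in\T^I$, the polynomial $z\mapsto G_y(zt)$ has degree at most $D|I|$ and no root in the open unit disc. Factoring it gives $|G_y(t)|\le2^{D|I|}|G_y(0)|$. The maximum principle, applied outside the unit disc to each variable in turn, now yields
$$
|F(y,\ldots,y)|\le|G_y(0)|\prod_{i\in I}(2R_i)^D\qquad(y\in\T).
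$$
Finally, $G_y(0)$ equals $1$ at $y=0$ and has no zero with $|y|\le1$, so $\int\log|G_y(0)|\,dy=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}: upper bound]
Take the pairs $(N_i,f_i)$ of Lemma \ref{lem:row} independent, and let
$$
F(y_1,\ldots,y_n):=\Res(f_1(y_1,\cdot),\ldots,f_n(y_n,\cdot)).
$$
Then $F(0)=1$, and $F$ has degree at most $d^n$ in each variable. By \eqref{eq:resdet} and Lemma \ref{lem:compare},
$$
\E M(X)\le\E\Big[d^{-n}\int\log|F(y,\ldots,y)|\,dy\Big]+n\varepsilon_d.
$$
Fix a realization and any $w>0$, and put $R_i:=80\|w\|_{i,N_i}/w_i$. Suppose $R_i|y_i|<1$ for all $i$. Given $u\ne0$, let $i$ maximize $|u_i|/w_i$. By monotonicity, $80|y_i|\,\|u\|_{i,N_i}\le R_i|y_i||u_i|<|u_i|$, so $f_i(y_i,u)\ne0$. The forms thus have no common nonzero root, and $F(y_1,\ldots,y_n)\ne0$. By Lemma \ref{lem:mahler}, the quantity in brackets is at most $\sum_i\log_+(2R_i)$. Take the infimum over $w$, and let $d\to\infty$.
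\end{proof}

\subsection{The lower bound}

We first reduce to complex entries.

\begin{lem}\label{lem:subh}
Let $Z$ have independent rotation invariant entries, and let $Z'$ be obtained from $Z$ by setting a fixed set of entries to zero. If $\Psi=M$ or $\Psi=\rho$, then
$$
\E\Psi(Z')\le\E\Psi(Z),\qquad\E\Psi(Z/2)\le\E\Psi(\re Z).
$$
\end{lem}

\begin{proof}
Both functions are subharmonic on complex lines: $M$ by its integral formula, and $\rho$ by Vesentini's theorem \cite{Ves}. Both satisfy $\Psi(yZ)=\Psi(Z)$ for $y\in\T$. Hence $\Psi(Z')\le\int\Psi(Z'+y(Z-Z'))\,dy$ and
$$
\Psi(Z/2)\le\int\Psi\big((Z+y^2\bar Z)/2\big)\,dy=\int\Psi(\re(\bar yZ))\,dy.
$$
Take expectations.
\end{proof}

The weak moments of $\re Z=(Z+\bar Z)/2$ do not exceed those of $Z$. So we may assume in this subsection that $X_{ij}=b_{ij}\xi_{ij}$.

\begin{lem}\label{lem:potential}
For all $u$, we have $\E\log|u_i-x_i\cdot u|\ge\E\log\max(|u_i|,c\|u\|_{i,N_i})$.
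\end{lem}

\begin{proof}
Let $Y:=x_i\cdot u$, which we may assume is not identically zero. By rotation invariance, the left side equals $\E\log\max(|u_i|,|Y|)$, and $\|u\|_{i,m}=\|Y\|_{L_m}$. We use that
$$
\|Y\|_{L_{2m}}\le C\|Y\|_{L_m}\quad(m\ge1),\qquad\E\log_+\frac{\|Y\|_{L_1}}{|Y|}\le C.
$$
Both facts are elementary for Gaussians. For uniform phases, the first follows from \eqref{eq:hit} below, and the second from Ullrich's inequality $e^{\E\log|Y|}\gtrsim\|Y\|_{L_1}$ \cite{Ull}.

By the Paley--Zygmund inequality, there is a universal integer $L$ such that $\P[|Y|\ge\frac12\|Y\|_{L_m}]\ge2^{-Lm}$ for all $m$. Couple $|Y|$ and $N_i$ monotonically. Then $|Y|\ge\frac12\|Y\|_{L_m}$ on $\{N_i>Lm\}$, and consequently $|Y|\ge c\|u\|_{i,N_i}$ on $\{N_i>L\}$. The event $\{N_i\le L\}$ has probability at least $1/2$, so the conditional mean of $\log|Y|$ on it is at least $\log(c\|u\|_{i,L})$. Jensen's inequality on that event completes the proof.
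\end{proof}

A \emph{partial map} is a map $\sigma:A\to[n]$ with $A\subseteq[n]$. For $i\notin A$, let $\sigma_{ij}$ be its extension by $i\mapsto j$. We think of $H(\sigma)$ below as the size of a minor, and of (b) as an expansion along row $i$.

\begin{prop}\label{prop:expand}
Let $\|\cdot\|_1,\ldots,\|\cdot\|_n$ be monotone seminorms, and let $H$ be a nonnegative function on partial maps such that
\begin{enumerate}
\item[(a)] $H(\sigma)\ge1$ if $\sigma$ is a permutation of its domain;
\item[(b)] $H(\sigma)\ge\|(H(\sigma_{ij}))_{j\le n}\|_i$ if $i$ is not in the domain of $\sigma$.
\end{enumerate}
Then
$$
\log H(\varnothing)\ge\inf_{w>0}\sum_i\log_+\frac{\|w\|_i}{8ew_i}.
$$
\end{prop}

We postpone its proof to the next subsection.

\begin{proof}[Proof of Theorem \ref{thm:main}: lower bound]
Given $N=(N_i)$, let $K_i$ be independent forms provided by Lemma \ref{lem:form} for the seminorms $\|u\|_i:=\max(|u_i|,c\|u\|_{i,N_i})$. The law of $K_i$ depends only on $N_i$, so the $K_i$ are also unconditionally independent. Rotation invariance and Lemmas \ref{lem:compare} and \ref{lem:potential} give
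$$
\E M(X)=\E\log|\det(1-X)|\ge\E\cR(K_1,\ldots,K_n).
$$
Now condition on $N$. For $\sigma:A\to[n]$, let $\cR_\sigma$ be the value of $\cR$ after $K_i$ is replaced by $u_{\sigma(i)}^d$ for every $i\in A$. Set
$$
H(\sigma):=\exp\big(\E[\cR_\sigma\mid N]+(n-|A|)\varepsilon_d\big).
$$
Let $i\notin A$, let $a$ be a minorant of $\|\cdot\|_i$, and let $q$ be a probability vector. By \eqref{eq:gibbs}, the conditional potential of $K_i$, increased by $\varepsilon_d$, dominates that of the form which equals $(a_ju_j/q_j)^d$ with probability $q_j$. Lemma \ref{lem:compare} yields
$$
\log H(\sigma)\ge\sum_jq_j\log\frac{a_jH(\sigma_{ij})}{q_j}.
$$
Maximizing over $a,q$ gives (b). In particular $H(\sigma)\ge H(\sigma_{ii})$. Since $H=1$ on permutations of $[n]$, property (a) follows. Proposition \ref{prop:expand} now gives $\E M(X)\ge\E\Lambda(8e/c)-n\varepsilon_d$, and we let $d\to\infty$.
\end{proof}

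\subsection{Proof of Proposition \ref{prop:expand}}

\subsubsection{Duality}

For a nonnegative matrix $\nu$, write $\nu_i:=\sum_j\nu_{ij}$ and $|\nu|:=\sum_i\nu_i$. We call $\nu$ a \emph{flow} if $\sum_j\nu_{ji}=\nu_i\le1$ for every $i$. Define
$$
\val_Q(\nu):=\sum_{i,j}\nu_{ij}\log\frac{Q_{ij}\nu_i}{\nu_{ij}}.
$$
For a flow, this is unchanged when $Q_{ij}$ is replaced by $Q_{ij}w_j/w_i$. Hence \eqref{eq:gibbs} and the Collatz--Wielandt formula give
\begin{equation}\label{eq:valrho}
\val_Q(\nu)\le|\nu|\log\rho(Q).
\end{equation}

\begin{lem}\label{lem:dual}
We have $\Phi(Q)=\max_\nu\val_Q(\nu)$, the maximum being over flows. Moreover, for monotone seminorms $\|\cdot\|_i$,
$$
\inf_{w>0}\sum_i\log_+\frac{\|w\|_i}{w_i}=\max_P\Phi(P),
$$
where $P$ ranges over the matrices whose $i$th row is a minorant of $\|\cdot\|_i$ for all $i$.
\end{lem}

\begin{proof}
Write $w_i=e^{s_i}$. By \eqref{eq:gibbs}, the sum on the left is the maximum of
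$$
\val_P(\nu)+\sum_{i,j}\nu_{ij}(s_j-s_i)
$$
over such $P$ and all $\nu\ge0$ with $\nu_i\le1$. The pairs $(\nu_{ij},\nu_iP_{ij})$ range over a compact convex set. The expression is concave and upper semicontinuous in these variables, and affine in $s$. By the minimax theorem we may take the infimum over $s$ first, and it is $-\infty$ unless $\nu$ is a flow. The left side therefore equals $\max_{P,\nu}\val_P(\nu)$. The case $\|w\|_i=\sum_jQ_{ij}|w_j|$ gives the first claim, and the second follows.
\end{proof}

A \emph{family} $\Gamma$ is a possibly empty set of disjoint cycles, with weight $Q_\Gamma:=\prod_{\gamma\in\Gamma}Q_\gamma$. We identify cycles and families with their vertex sets when no confusion can arise. Note that $\per(1+Q)=\sum_\Gamma Q_\Gamma$.

\begin{lem}\label{lem:per}
For $Q\ge0$, we have $\log\per(1+Q)\ge\Phi(Q/2e)$.
\end{lem}

\begin{proof}
Gurvits' form \cite{GS} of Schrijver's inequality \cite{Schr} states that, for $A\ge0$ and doubly stochastic $D$,
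$$
\log\per A\ge\sum_{i,j}\Big[D_{ij}\log\frac{A_{ij}}{D_{ij}}+(1-D_{ij})\log(1-D_{ij})\Big].
$$
Given a flow $\nu$, let $\mu_i:=\nu_i-\nu_{ii}$. Take $A=1+Q$, $D_{ij}=\nu_{ij}$ for $j\ne i$, and $D_{ii}=1-\mu_i\ge\nu_{ii}$. Since $(1-x)\log(1-x)\ge-x$, row $i$ contributes at least
$$
\sum_j\nu_{ij}\log Q_{ij}+\sum_{j\ne i}\nu_{ij}\log\frac{\mu_i}{\nu_{ij}}-\mu_i
\ \ge\ \sum_j\nu_{ij}\log\frac{Q_{ij}\nu_i}{\nu_{ij}}-\nu_i\log2-\nu_i.
$$
The last step uses that a distribution on two points has entropy at most $\log2$. Summing over $i$ gives $\val_{Q/2e}(\nu)$.
\end{proof}

\subsubsection{Removing cycles}

The permanent counts all cycles, including those too light to produce an eigenvalue. The next two lemmas allow us to discard these.

\begin{lem}\label{lem:loops}
If $Q\ge0$ and $\sum_{\gamma\ni i}(2Q)_\gamma\le1$ for every $i$, then $\rho(Q)\le1$.
\end{lem}

\begin{proof}
We show by induction on $|V|$ that $\sum_{m\ge0}(Q_V^m)_{ii}\le2$ for $i\in V$. Consider a walk in $V$ from $i$, stopped at its first return. Erasing loops decomposes it into a cycle $\gamma\ni i$ and closed walks in $V\setminus\{i\}$ attached at the other vertices of $\gamma$. Such walks thus have total weight at most $\sum_{\gamma\ni i}Q_\gamma2^{|\gamma|-1}\le1/2$. Summing over the number of returns completes the induction. Hence $\sum_m\mathrm{Tr}\,Q^m<\infty$, which implies the claim.
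\end{proof}

\begin{lem}\label{lem:acyclic}
Let $Q\ge0$ and $\rho(Q_J)\le1/2$. By setting some entries of $Q$ to zero, one can obtain a matrix $Q'$ with $\Phi(2Q')\ge\Phi(Q)$ and $Q'_\gamma=0$ for all cycles $\gamma\subseteq J$.
\end{lem}

\begin{proof}
Take a flow $\nu$ with $\val_Q(\nu)=\Phi(Q)$. As long as its support contains a cycle inside $J$, subtract the largest possible multiple of that cycle. This ends with $\nu=\nu'+\nu''$, where $\nu''$ is a flow supported in $J\times J$ and the support of $\nu'$ has no cycle inside $J$. The entropy of a mixture of two distributions exceeds the corresponding average of their entropies by at most $\log2$. Applying this to each row gives
$$
\val_Q(\nu)\le\val_{2Q}(\nu')+\val_{2Q}(\nu'').
$$
The last term is nonpositive by \eqref{eq:valrho}. Let $Q'$ be the restriction of $Q$ to the support of $\nu'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:expand}]
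By Lemma \ref{lem:dual}, it suffices to prove $\log H(\varnothing)\ge\Phi(P/8e)$ whenever the rows of $P$ are minorants. For such $P$, (b) gives $H(\sigma)\ge\sum_jP_{ij}H(\sigma_{ij})$.

Let $h(V)\ge1$ be the minimum of $H$ over permutations of $[n]\setminus V$, so that $h([n])=H(\varnothing)$. For $i\in V$, expand along row $i$, expand the $j$th term along row $j$, and so on. Keep only the terms that move to a new vertex of $V$ or return to $i$, and stop on returning. This gives
\begin{equation}\label{eq:h}
h(V)\ge\sum_{i\in\gamma\subseteq V}P_\gamma\,h(V\setminus\gamma).
\end{equation}

Call $V$ \emph{light} if $\sum_{i\in\gamma\subseteq V}(P/2)_\gamma<1$ for all $i\in V$. Let $\tau(V)$ be the least number of vertices whose removal makes $V$ light. We claim that $h(V)\ge2^{\tau(V)}$. This is clear if $V$ is light. Otherwise, choose a vertex $i$ at which lightness fails. Since $\tau(V\setminus\gamma)\ge\tau(V)-|\gamma|$, induction and \eqref{eq:h} give
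$$
h(V)\ge2^{\tau(V)}\sum_{i\in\gamma\subseteq V}(P/2)_\gamma\ge2^{\tau(V)}.
$$

For $I\subseteq[n]$, let $\mathcal F(I)$ consist of the families all of whose cycles meet $I$, and put $\Sigma(I):=\sum_{\Gamma\in\mathcal F(I)}P_\Gamma h([n]\setminus\Gamma)$. A member of $\mathcal F(I\cup\{i\})$ is a member of $\mathcal F(I)$, possibly together with one cycle through $i$. So \eqref{eq:h} gives $\Sigma(I\cup\{i\})\le2\Sigma(I)$, and therefore $\Sigma(I)\le2^{|I|}h([n])$.

Now choose $I$ with $|I|=\tau([n])$ such that $J:=[n]\setminus I$ is light. If $\Gamma$ covers $k$ vertices, then $h([n]\setminus\Gamma)\ge2^{|I|-k}$. The factors $2^{|I|}$ cancel, and
$$
h([n])\ge\sum_{\Gamma\in\mathcal F(I)}(P/2)_\Gamma.
$$
By Lemma \ref{lem:loops}, $\rho(P_J)\le4$. Applying Lemma \ref{lem:acyclic} to $P/8e$, we obtain $P'\le P$ with no cycle inside $J$ and $\Phi(P'/4e)\ge\Phi(P/8e)$. Every family with $P'_\Gamma>0$ lies in $\mathcal F(I)$. Hence, by Lemma \ref{lem:per},
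$$
\log h([n])\ge\log\per(1+P'/2)\ge\Phi(P'/4e)\ge\Phi(P/8e).\qedhere
$$
\end{proof}

\subsection{Proof of Corollary \ref{cor:count}}

Let $F(t):=\E\Lambda(e^t)$ and $G(t):=\E M(e^{-t}X)$, and let $k(t)$ be the expected number of eigenvalues with $|\lambda_i|>e^t$. By Lemma \ref{lem:dual}, $F$ is convex and nonincreasing. Theorem \ref{thm:main} gives $F(t+a)\le G(t)\le F(t-a)$ for a universal $a\ge1$. Therefore
\begin{align*}
4a\,k(t)&\ge G(t)-G(t+4a)\ge F(t+a)-F(t+3a)\ge2a\,\Delta(e^{t+3a}),\\
2a\,k(t)&\le G(t-2a)-G(t)\le F(t-3a)-F(t+a)\le4a\,\Delta(e^{t-3a}).
\end{align*}
This proves the corollary with $C=e^{3a}$. \qed

\section{Spectral radius estimates}\label{sec:radius}

In this section $X$ is Gaussian. Write
$$
N:=\diag(N_i),\qquad W:=\diag(1+g_i^2),\qquad\kappa:=\max_k\kappa_k^*(\log k).
$$
Theorem \ref{thm:main} now reads
\begin{equation}\label{eq:gauss}
\tfrac12\E\Phi(NS/C_0)\le\E M(X)\le\tfrac12\E\Phi(C_0NS)
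\end{equation}
for a universal $C_0\ge1$. We assume that some cycle has positive weight, as otherwise all quantities in Theorem \ref{thm:radius} vanish. Let $\mu$ be the median of $\sqrt{\rho(WS)}$. We will prove
\begin{equation}\label{eq:chain}
\E\rho(X)\lesssim\mu\lesssim\kappa\lesssim\E\rho(X).
\end{equation}

\subsection{The upper bounds}

\begin{lem}\label{lem:up1}
$\E\rho(X)\lesssim\mu$.
\end{lem}

\begin{proof}
Rescale so that $\mu=1$. For $j\ge1$, let $U_j\ge0$ be the maximum of $\val_{WS}(\nu)$ over flows with $|\nu|\le j$. By \eqref{eq:valrho}, $\P[U_j=0]\ge1/2$. We have
$$
\val_{WS}(\nu)=\val_S(\nu)+\sum_i\nu_i\log(1+g_i^2),\qquad\sum_i\nu_i^2\le j,
$$
so $U_j$ is a $\sqrt j$-Lipschitz function of $(g_i)$. Gaussian concentration gives $\P[U_j>s]\le e^{-s^2/2j}$.

Let $a\ge1$. If $\Phi(e^{-a}WS)>0$, an optimal flow has $\max_i\nu_i=1$ by homogeneity. Then $j:=\lceil|\nu|\rceil\le2|\nu|$. Consequently
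$$
\E\Phi(e^{-a}WS)\le\sum_{j\ge1}\E(U_j-aj/2)_+\lesssim\sum_{j\ge1}\sqrt j\,e^{-a^2j/8}\lesssim e^{-a^2/8}.
$$
The variable $N_i$ is stochastically dominated by $C(1+g_i^2)$, and $\P[\rho(X)>er]\le\E M(X/r)$. So \eqref{eq:gauss} gives $\P[\rho(X)>Ce^{a/2}]\lesssim e^{-a^2/8}$. Integrating this tail proves the lemma.
\end{proof}

\begin{lem}\label{lem:up2}
$\mu\lesssim\kappa$.
\end{lem}

\begin{proof}
For each $k$, fewer than $k$ indices have $\kappa_i(\log k)>\kappa$. Assigning the labels $n,n-1,\ldots,1$ in turn, we can relabel so that $\kappa_i(\log i)\le\kappa$ for every $i$.

Let $x_j:=1+g_j^2$. Integration by parts gives $\E x_j^{t+1}\le2(1+t)\E x_j^t$ for integers $t\ge0$. Fix $i,\ell$ and put $q:=\lfloor\log i/\ell\rfloor+1$. Expand $\E\,c_{i,\ell}(x)^q$ as a sum over cycles $\gamma_1,\ldots,\gamma_q$. Let $t_j$ count those of $\gamma_1,\ldots,\gamma_{q-1}$ that contain $j$, so that $\sum_jt_j\le\log i$. Summing over $\gamma_q$ multiplies the term for $\gamma_1,\ldots,\gamma_{q-1}$ by at most $2^\ell c_{i,\ell}(1+t)\le(2\kappa^2)^\ell$. Iterating, we get $\E\,c_{i,\ell}(x)^q\le(2\kappa^2)^{q\ell}$.

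Since $2q\ell\ge\ell+\log i$, Markov's inequality yields
$$
\P\big[c_{i,\ell}(x)>(2e^4\kappa^2)^\ell\big]\le e^{-2\ell}i^{-2}.
$$
These probabilities sum to less than $1/2$. When none of the events occurs, Lemma \ref{lem:loops} applies to $WS/(8e^4\kappa^2)$. Thus $\mu^2\le8e^4\kappa^2$.
\end{proof}

\subsection{The lower bound}

By Lemma \ref{lem:subh}, we may assume here that $X$ is complex Gaussian. We begin with a lower bound that ignores the fluctuations of the rows but holds with high probability.

\begin{lem}\label{lem:small}
$\E e^{-M(X)}\le e^{-\Phi(S/C)/2}$. In particular, $\E\rho(X)\gtrsim\sqrt{\rho(S)}$.
\end{lem}

\begin{proof}
For $\sigma:A\to[n]$, let $D_\sigma(y)$ be the determinant of $1-yX$ after row $i$ is replaced by the coordinate vector $e_{\sigma(i)}$ for every $i\in A$. Put
$$
m_\sigma:=\int\log|D_\sigma(y)|\,dy,\qquad H(\sigma):=1/\E e^{-m_\sigma}.
$$
If $\sigma$ permutes $A$, then $m_\sigma=M(X_{[n]\setminus A})\ge0$, so $H(\sigma)\ge1$.

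Let $i\notin A$, and let $\E_i$ denote expectation over row $i$. Given the other rows, $D_\sigma(y)$ is a complex Gaussian variable with variance $s(y)^2:=\sum_jb_{ij}^2|D_{\sigma_{ij}}(y)|^2$. A standard complex Gaussian $g$ satisfies $\E|z+g|^{-1}\le\sqrt\pi$ for all $z$. So, unless $s\equiv0$, Jensen's inequality gives
$$
\E_i\exp\int\log\frac{s(y)}{|D_\sigma(y)|}\,dy\le\sqrt\pi.
$$
In either case $\E_ie^{-m_\sigma}\le\sqrt\pi\exp(-\int\log s\,dy)$. Let $a$ be a minorant of $\|w\|_i:=(\pi^{-1}\sum_jb_{ij}^2|w_j|^2)^{1/2}$, and let $q$ be a probability vector. By \eqref{eq:gibbs} and H\"older's inequality,
$$
\E e^{-m_\sigma}\le\E\prod_j\Big(\frac{q_j}{a_j}e^{-m_{\sigma_{ij}}}\Big)^{q_j}\le\prod_j\Big(\frac{q_j}{a_jH(\sigma_{ij})}\Big)^{q_j}.
$$
Optimizing over $a,q$ gives condition (b) of Proposition \ref{prop:expand}, and the first claim follows. It implies $\P[\rho(X)\le1]\le(C/\rho(S))^{1/2}$, and rescaling gives the second.
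\end{proof}

\begin{prop}\label{prop:low}
$\kappa\lesssim\E\rho(X)$.
\end{prop}

\begin{proof}
Rescale so that $\kappa^2/8=L:=4e^2C_0$. We must show that $\E\rho(X)\gtrsim1$. By Lemma \ref{lem:small}, we may assume $\rho(S)\le1/2$. Let $G:=(1-S)^{-1}$.

Choose $k$ with $\kappa=\kappa_k^*(\log k)$, and put $p:=\frac14\log k$. Note that $1+\lfloor t/4\rfloor\ge(1+t)/8$. There is thus a set $A$ of $k$ indices, and for each $i\in A$ a length $\ell_i$ and a nonnegative integer vector $t^i$, such that
$$
\sum_jt^i_j\le p,\qquad c_{i,\ell_i}(1+t^i)\ge L^{\ell_i}.
$$

\smallskip\noindent\textbf{Disjoint blocks.}
For $i\in A$, give each cycle $\gamma\ni i$ of length $\ell_i$ the mass $L^{-\ell_i}S_\gamma\prod_{j\in\gamma}(1+t^i_j)\le e^pS_\gamma$. The total mass is at least $1$. Let $\pi_i(v)$ be the mass of those cycles that contain $v$. Cutting them at $i$ and $v$ shows that $\pi_i(v)\le e^pG_{iv}G_{vi}$.

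Choose $w>0$ with $Sw\le\frac23w$, so that $G^2w\le9w$. Bounding a minimum by a geometric mean, and that by a weighted arithmetic mean, we get
$$
o_{ij}:=\sum_v\min(\pi_i(v),\pi_j(v))\le\frac{e^p}2\Big((G^2)_{ij}\frac{w_j}{w_i}+(G^2)_{ji}\frac{w_i}{w_j}\Big).
$$
Hence $\sum_{i,j\in A}o_{ij}\le9e^pk$.

Select each $i\in A$ independently with probability $\delta:=e^{-p}/36$. Then discard every $i$ for which the sum of $o_{ij}$ over selected $j\ne i$ exceeds $1/2$. On average, at most $18\delta^2e^pk=\delta k/2$ indices are discarded. So there is $A'\subseteq A$ with
$$
|A'|\ge e^{-p}k/72,\qquad\sum_{j\in A'\setminus\{i\}}o_{ij}\le\tfrac12\quad(i\in A').
$$
For $i\in A'$, let $V_i$ be the set of $v$ with $\pi_i(v)>\pi_j(v)$ for all $j\in A'\setminus\{i\}$. These sets are disjoint, and $\sum_{v\notin V_i}\pi_i(v)\le1/2$. Therefore the cycles associated with $i$ that lie inside $V_i$ have mass at least $1/2$.

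\smallskip\noindent\textbf{One block.}
Fix $i\in A'$, and let $Q$ be the restriction of $\diag(1+t^i)S$ to $V_i\times V_i$. Then $\rho(Q)^{\ell_i}\ge(Q^{\ell_i})_{ii}\ge L^{\ell_i}/2$, so $\Phi(Q/2C_0)\ge\log(L/4C_0)=2$. Let $B$ be the support of $t^i$, which has at most $p$ elements. Apply Lemma \ref{lem:acyclic} to $Q/2C_0$ with $J=[n]\setminus B$. We obtain a profile $S'$, the restriction of $S$ to a subset of $V_i\times V_i$, such that
$$
\Phi(\diag(1+t^i)S'/C_0)\ge2
$$
and every cycle with $S'_\gamma>0$ meets $B$. Let $X^i$ be the restriction of $X$ to the same entries.

The event that $N_j\ge1+t^i_j$ for all $j$ has probability at least $2^{-p}$. So \eqref{eq:gauss} gives $\E M(X^i)\ge2^{-p}$. On the other hand, distinct monomials of a determinant are orthogonal, and therefore
$$
\E e^{2M(X^i)}\le\int\E|\det(1-yX^i)|^2dy=\per(1+S')\le\prod_{v\in B}\Big(1+\sum_{\gamma\ni v}S_\gamma\Big)\le2^p.
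$$
Here we bounded each factor by $G_{vv}\le\sum_m\rho(S)^m\le2$. As $M^2\le e^{2M}$, the Cauchy--Schwarz inequality gives $\P[\rho(X^i)>1]\ge8^{-p}$.

\smallskip\noindent\textbf{Conclusion.}
The matrices $X^i$ are independent and occupy disjoint diagonal blocks. Since $8e<e^4$, we have $|A'|8^{-p}\ge1/72$. By Lemma \ref{lem:subh},
$$
\E\rho(X)\ge\E\max_{i\in A'}\rho(X^i)\ge1-e^{-1/72}.\qedhere
$$
\end{proof}

\subsection{Proofs of Theorem \ref{thm:radius} and Corollary \ref{cor:sym}}

\begin{proof}[Proof of Theorem \ref{thm:radius}]
We have established \eqref{eq:chain}. The function $\log\rho(WS)$ is $1$-Lipschitz in $(g_i)$, so $\mu\asymp\E\sqrt{\rho(WS)}$ by Gaussian concentration. It remains to replace $1+g_i^2$ by $g_i^2$. One direction is monotonicity. For the other, recall that $\log\rho(\diag(e^{s_i})S)$ is convex in $s$ \cite{Kin}. Condition on the variables $\max(g_i^2,1)$. The conditional mean of $\log g_i^2$ is at least $\log(1+g_i^2)-C$, so Jensen's inequality gives $\E\sqrt{\rho(\diag(g_i^2)S)}\gtrsim\E\sqrt{\rho(WS)}$.
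\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sym}]
Cycles of length one and two show that $\kappa_i(p)^4\ge p\alpha_i^4/2$ and $\kappa_i(p)^2\ge p\beta_i^2/2$. Together with Lemma \ref{lem:small} and $\rho(S)=\|S\|$, this proves the lower bound.

For the upper bound, rescale so that the right side equals $1$. Fix $k$, and put $p:=\frac13\log k$. Let $I$ consist of the indices with $p\alpha_i^4>1$ or $p\beta_i^2>1$, and let $J:=[n]\setminus I$. Then $|I|\le2e^p$. If $t\ge0$, $\sum_jt_j\le p$ and $T:=\diag(\sqrt{t_j})_{j\in J}$, then
$$
\rho((1+T^2)S_J)\le\|(1+T)S_J(1+T)\|\le\|S\|+2\|TS_J\|_{\rm HS}+\|TS_JT\|_{\rm HS}\le4.
$$
So cycles inside $J$ contribute at most $4^\ell$ to $c_{i,\ell}(1+t)$.

Let $a_{i,\ell}$ be the sum of $S_\gamma$ over cycles $\gamma\ni i$ of length $\ell$ that meet $I$. Since $(S^\ell)_{jj}\le1$, we have $\sum_ia_{i,\ell}\le\ell|I|$. The number of $i$ with $e^pa_{i,\ell}>4^\ell$ for some $\ell$ is thus at most $2e^{2p}\sum_\ell\ell4^{-\ell}<k$. Every other $i$ satisfies $c_{i,\ell}(1+t)\le2\cdot4^\ell$ for all $\ell$ and all $t$ as above. For these $i$ we get $\kappa_i(\log k)^2\le3\kappa_i(p)^2\le24$, so $\kappa^2\le24$.
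\end{proof}

\section{Extensions and complements}\label{sec:ext}

\subsection{General independent entries}

Let $\xi_j$ be i.i.d.\ uniform on $\T$. By the contraction principle and the known moment estimate for random signs \cite{Hit}, we have for $a_j\ge0$
\begin{equation}\label{eq:hit}
\Big\|\sum_ja_j\xi_j\Big\|_{L_m}\asymp\Big\|\sum_ja_j\re\xi_j\Big\|_{L_m}\asymp
\sum_{j\le m}a_j^*+\sqrt m\Big(\sum_{j>m}(a_j^*)^2\Big)^{1/2}=:\|a\|_{(m)}.
\end{equation}
A rotation invariant variable has the form $b\xi$, with $b\ge0$ independent of $\xi$. A real symmetric unimodal variable has the law of $b\re\xi$ for such a pair. Indeed, it is a scale mixture of uniform distributions on $[-1,1]$, and a coordinate of a uniform point of the sphere in $\mathbb R^3$ has that distribution. Applying Theorem \ref{thm:main} conditionally on the amplitudes $b$ gives the following.

\begin{cor}\label{cor:general}
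Let $X$ have independent entries that are all rotation invariant, or all real, symmetric and unimodal. Let $b_{ij}$ be their random amplitudes as above, independent of $(N_i)$, and set
$$
\tilde\Lambda(r):=\inf_{w>0}\sum_i\log_+\frac{\|(b_{ij}w_j)_j\|_{(N_i)}}{rw_i}.
$$
Then $\E\tilde\Lambda(Cr)\le\E M(X/r)\le\E\tilde\Lambda(r/C)$ for all $r>0$, with a universal constant $C$.
\end{cor}

\begin{example}
The lower bound of Theorem \ref{thm:main} is false for random signs. Let $X$ be block cyclic, with $k$ independent $2\times2$ sign matrices in the block positions $(l,l+1)$ modulo $k$. If two consecutive blocks have product zero, then $X$ is nilpotent. This happens with probability at least $1-(1-2^{-8})^{\lfloor k/2\rfloor}$. As $\|X\|\le2$, it follows that $\E M(X/r)\to0$ as $k\to\infty$ for each $r>0$. However, $\Lambda(r)\ge2k\log(1/r)$.
\end{example}

\subsection{A sharp constant}

For complex Gaussian matrices, the comparison principle gives an upper bound with no loss in the constant.

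\begin{thm}
Let $X_{ij}=b_{ij}g_{ij}$ be complex Gaussian, and let $E$ be a diagonal matrix with i.i.d.\ standard exponential entries $E_i$. Then $\E M(X)\le\frac12\E\Phi(ES)$, with equality if $S$ is diagonal. In particular,
$$
\E\sum_i|\lambda_i|^{2p}\le n\,\E\rho(ES)^p\qquad\text{for all }p>0.
$$
\end{thm}

\begin{proof}
Let $\|u\|_i^2:=\max(|u_i|^2,E_i\sum_jb_{ij}^2|u_j|^2)$. Then $\E\log|u_i-x_i\cdot u|=\E\log\|u\|_i$. With $K_i$ as in Lemma \ref{lem:form}, we obtain $\E M(X)\le\E\cR(K_1,\ldots,K_n)+n\varepsilon_d$ from Lemma \ref{lem:compare}.

Condition on $E$ and fix $w>0$. We have $\|u\|_i\le\|w\|_i\max_j|u_j|/w_j$. By Jensen's formula, the potential of $K_i$ is therefore at most that of $\|w\|_i^d\sum_j\omega_{ij}(u_j/w_j)^d$, where the $\omega_{ij}$ are i.i.d.\ uniform on $\T$. Lemma \ref{lem:compare} and \eqref{eq:resdet} give
$$
\E[\cR(K_1,\ldots,K_n)\mid E]\le\sum_i\log\frac{\|w\|_i}{w_i}+\frac{\log n!}d.
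$$
Minimizing over $w$ and letting $d\to\infty$ proves the first inequality. Equality for diagonal $S$ is immediate. For the last claim, apply the inequality to $X/r$, use $\Phi(Q)\le n\log_+\rho(Q)$, and integrate against $4p^2r^{2p-1}dr$.
\end{proof}

\end{document}
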